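\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\B{\mathbf B}
\def\ep{\epsilon}
\def\Tr{{\rm Tr}}
\def\QED{\hfill$\Box$\medskip}
\def\Proof{\noindent{\it Proof: }}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Sharp conditions for the homogenization of Hamilton-Jacobi equations in space-time ergodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hamilton-Jacobi equations whose coefficients oscillate in both space and time do not enjoy uniform Lipschitz bounds. In stationary ergodic media, their homogenization has been proved for convex Hamiltonians of power growth, and this growth had to be super-quadratic in the presence of a degenerate diffusion. It is natural to ask which of these restrictions are really needed.

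We show that convexity and superlinearity alone imply almost sure homogenization, for any bounded, possibly degenerate or controlled, diffusion with a Lipschitz square root. Conversely, in dimension at least two, every nonconvex superlinear Hamiltonian fails to homogenize in some smooth and arbitrarily small potential. If no uniform regularity is imposed on the diffusion, then the Hamiltonian $|Du|^q$ homogenizes in all media exactly when $q>2$. The positive result rests on a Harnack type inequality, which takes the place of H\"older estimates.
\end{abstract}

\section{Introduction}\label{se:intro}
This paper deals with the limit, as $\ep\to0$, of the solution to the Hamilton-Jacobi equation
\begin{equation}\label{intro:HJ}
u^\ep_t-\ep\,\Tr\Big(a\Big(\frac x\ep,\frac t\ep,\omega\Big)D^2u^\ep\Big)+H\Big(\frac x\ep,\frac t\ep,Du^\ep,\omega\Big)=0\qquad{\rm in}\quad\R^N\times(0,\infty)
\end{equation}
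with a uniformly continuous initial datum $g$. The coefficients are continuous random fields, stationary and ergodic under translations of space and time, such that:
\begin{itemize}
\item there are continuous nondecreasing functions $h_\pm:[0,\infty)\to\R$ for which
\begin{equation}\label{intro:growth}
h_-(|z|)\le H(x,t,z,\omega)\le h_+(|z|),\qquad\lim_{r\to\infty}\frac{h_-(r)}r=+\infty\,;
\end{equation}
\item $a=\sigma\sigma^*$, where $\sigma$ is bounded and locally Lipschitz continuous in $x$.
\end{itemize}
We ask for no relation between $h_-$ and $h_+$, no ellipticity, no modulus of continuity for $H$, and no mixing. By $u^\ep$ we mean the maximal viscosity solution, which is the only solution whenever the comparison principle holds. We say that \eqref{intro:HJ} {\em homogenizes} if there is a deterministic continuous function $\bar H$ such that, almost surely and for every $g$, $u^\ep$ converges locally uniformly to the solution of
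\begin{equation}\label{intro:eff}
\bar u_t+\bar H(D\bar u)=0\quad{\rm in}\quad\R^N\times(0,\infty),\qquad\bar u(\cdot,0)=g\,.
\end{equation}

We prove three results.
\begin{itemize}
\item[(I)] If $H$ is convex in $z$ and $\sigma$ is uniformly Lipschitz in $x$, then \eqref{intro:HJ} homogenizes. The uniform Lipschitz bound can be dropped if $h_-$ grows at least like $r^q$ with $q>2$. The same holds for Bellman equations with controlled diffusion (Theorem~\ref{th:main}).
\item[(II)] Let $N\ge2$ and let $H_0:\R^N\to\R$ be continuous and superlinear. Then $H=H_0(z)+V(x,t,\omega)$ homogenizes for all bounded smooth potentials $V$ {\em if and only if} $H_0$ is convex. This is true for $a=0$, for $a=I$, and for any other constant matrix $a\ge0$ (Theorems~\ref{th:main} and~\ref{th:nonconvex}).
\item[(III)] Let $N\ge2$ and $q>1$. Then $H=|z|^q+V(x,t,\omega)$ homogenizes for all bounded smooth $\sigma$ and $V$ {\em if and only if} $q>2$. For $q<2$, homogenization may fail even in the sense of $L^1_{\rm loc}$ convergence (Theorems~\ref{th:main} and~\ref{th:rough}).
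\end{itemize}

To place these statements, let us begin with convex Hamiltonians. For time independent media, homogenization was proved in \cite{So,RT} for first order equations, and in \cite{LS,KRV,AS,AT} for viscous ones. When the medium depends on time, uniform Lipschitz bounds are lost. Kosygina and Varadhan \cite{KV} treated the Laplacian and Schwab \cite{Sc} the case $a=0$, both for Hamiltonians of power growth. With homogenization in view, Cannarsa and Cardaliaguet \cite{CC} established H\"older estimates which are independent of the smoothness of the coefficients and allow $a$ to degenerate; see also \cite{CS}. These require $H$ to be comparable with $|z|^q$ for some $q>2$. Under this growth condition, and for Lipschitz $\sigma$, Jing, Souganidis and Tran \cite{JST} obtained homogenization. Theirs is the result closest to (I). As far as we know, the problem was open for degenerate diffusions even when $H=|z|^2+V(x,t,\omega)$.

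Statements (I) and (III) describe the role of the condition $q>2$ of \cite{CC}. It is superfluous for regular diffusions, and it is exactly what homogenization requires for rough ones. We are not aware of an earlier example in which a convex superlinear equation with bounded coefficients fails to homogenize. Superlinearity itself cannot be weakened to coercivity, as one sees by taking for $b$, in $u_t+b(x,t)|u_x|=0$, a velocity field with no asymptotic speed such as the one of Bakhtin and Li \cite{BL}.

Turning to nonconvex Hamiltonians, the first counterexample is due to Ziliotto \cite{Zi}. Feldman and Souganidis \cite{FS} extended it to Hamiltonians with a strict saddle point, and gave examples with space-time potentials as well. Viscous examples appear in \cite{FFZ} and, for a quasiconvex Hamiltonian, in \cite{Jin}. On the other hand, some nonconvex Hamiltonians, such as $(|z|^2-1)^2$ with $a=0$, homogenize in time independent ergodic potentials in every dimension \cite{ATY}. According to (II), for $N\ge2$ there are no such exceptions once the potential may depend on time.

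The proof of (I) uses no modulus of continuity for $u^\ep$. It consists of three steps:
\begin{enumerate}
\item the subadditive ergodic theorem is applied to the Lipschitz upper envelope of the solution with datum $K|x|$;
\item a Harnack type inequality shows that the solution has the same limit as its envelope;
\item convex combinations of such solutions provide approximate sub-correctors for all slopes.
\end{enumerate}
Subadditivity has been the basic tool of the subject since \cite{So,RT}. The use of solutions with a distant vertex as approximate correctors comes from \cite{AS,AT,JST}. The new point is the second step. The envelope only sees the largest values of a solution, so one has to exclude deep and narrow wells. We show that, if a solution $u$ lies above the cone $-A|(x,t)-(x_0,t_0)|$, then
$$
u(x,t_0)\le C\,\big(u(x_0,t_0)+|x-x_0|+\ep\big)\,.
$$
This inequality needs only superlinearity, and it suffices because every lower semicontinuous function is touched from below by cones at many points.

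Our counterexamples follow the scheme of \cite{Zi,FS}, in which thin sets are planted at a sparse sequence of scales. For (II), the new ingredient is a lemma saying that every nonconvex superlinear function has a saddle in a weak sense. For (III), we plant Y-shaped tubes which cannot be entered from the side, and in which the noise, not the controller, decides which branch is taken.

The paper is organized as follows. Section~\ref{se:preli} contains the assumptions and the basic properties of maximal solutions. The Harnack type inequality is proved in section~\ref{se:harnack}, and the homogenization theorem in section~\ref{se:convex}. The counterexamples are given in section~\ref{se:exa}.

\section{Notation and preliminaries}\label{se:preli}
Points of $\R^N\times\R$ are written $\xi=(x,t)$. We use $B(x,r)$ for open balls of $\R^N$ and $\B(\xi,r)$ for those of $\R^{N+1}$. For a matrix $\sigma$ we set $\|\sigma\|^2=\Tr(\sigma\sigma^*)$. Sub-solutions are real valued and upper semicontinuous, and are understood in the viscosity sense \cite{CIL}. The lower limit of a family $(u^\ep)$ is
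$$
\underline u(\xi)=\liminf_{\ep\to0,\ \xi'\to\xi}u^\ep(\xi')\,.
$$

Let $(\Omega,{\cal F},\P)$ be a probability space with a measurable, measure preserving, ergodic action $(\tau_\xi)$ of $\R^{N+1}$. We use the ergodic theorem in the following form (see \cite[Chapter 7]{JKO}): for every $E\in{\cal F}$, almost surely,
\begin{equation}\label{eq:ergodic}
{\bf 1}_E(\tau_{\xi/\ep}\,\omega)\rightharpoonup\P[E]\qquad\mbox{weakly in }L^2_{\rm loc}(\R^{N+1})\mbox{ as }\ep\to0\,.
\end{equation}

We consider, for $\ep\in(0,1]$, the equation
\begin{equation}\label{HJ}
u_t+F\Big(\frac x\ep,\frac t\ep,Du,\ep D^2u,\omega\Big)=0\,,
\end{equation}
where
$$
F(x,t,z,X,\omega)=\sup_\alpha\big\{-\Tr\big(a_\alpha(x,t,\omega)X\big)+H_\alpha(x,t,z,\omega)\big\},\qquad a_\alpha=\sigma_\alpha\sigma_\alpha^*\,.
$$
Equation \eqref{intro:HJ} corresponds to a single index $\alpha$. The following hypotheses are in force throughout:
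\begin{itemize}
\item $F$, $\sigma_\alpha$ and $H_\alpha$ are continuous for each $\omega$, $F$ is measurable in $\omega$, and $F(\xi+\xi',z,X,\omega)=F(\xi,z,X,\tau_{\xi'}\omega)$;
\item every $H_\alpha$ satisfies \eqref{intro:growth}, with the same $h_\pm$;
\item $\|\sigma_\alpha\|\le\Lambda$ for a constant $\Lambda\ge1$, and $\sigma_\alpha$ is Lipschitz in $x$ on compact subsets of $\R^{N+1}$.
\end{itemize}
We usually omit $\omega$. Setting $L_+(v)=\max_{r\ge0}\{r|v|-h_-(r)\}$, we have $H_\alpha\ge v\cdot z-L_+(v)$ for all $v\in\R^N$.

A function $w$ is {\em admissible from time $s$} if it is upper semicontinuous in $\R^N\times[s,\infty)$, is a sub-solution of \eqref{HJ} for $t>s$, and satisfies $w\le C_T(1+|x|)$ for $t\le T$, for every $T$.

\begin{Lemma}\label{le:barrier}
Let $w$ be admissible from time $s$, with $w(\cdot,s)\le K|\cdot-y|$. Then, for all $v\in\R^N$,
\begin{equation}\label{eq:barrier}
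w(x,t)\le K|x-y-(t-s)v|+(t-s)L_+(v)+2K\Lambda\sqrt{\ep(t-s)}\,.
\end{equation}
\end{Lemma}
\Proof For $r>0$, the function
$$
\psi=K\sqrt{r^2+|x-y-(t-s)v|^2}+(t-s)\big(L_+(v)+\ep K\Lambda^2/r\big)
$$
satisfies $\psi_t-\ep\Tr(a_\alpha D^2\psi)+v\cdot D\psi\ge L_+(v)$. Adding $\delta e^{C(t-s)}(1+|x|^2)$, with $C$ large, we obtain a strict classical super-solution of \eqref{HJ} which exceeds $w$ at time $s$ and for large $|x|$. Hence it exceeds $w$ everywhere. Let $\delta\to0$ and minimize over $r$.
\QED

Let $g$ be uniformly continuous. The {\em maximal solution} with datum $g$ at time $s$ is the supremum $u$ of all admissible $w$ such that $w(\cdot,s)\le g$.

\begin{Lemma}\label{le:max}
The maximal solution is admissible, and its lower semicontinuous envelope is a super-solution of \eqref{HJ}. Moreover:
\begin{itemize}
\item[(i)] for every $\delta>0$ there is $C_\delta$, independent of $\ep$ and $\omega$, such that $|u(x,t)-g(x)|\le\delta+C_\delta(t-s)$;
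\item[(ii)] let $w$ be upper semicontinuous in an open set $\O\subset\R^N\times(s,\infty)$. If $\{w>u\}$ is relatively compact in $\O$ and $w$ satisfies the sub-solution inequality at each point of this set, then $w\le u$ in $\O$.
\end{itemize}
\end{Lemma}
\Proof Choose $K$ such that $|g(x)-g(y)|\le\delta/2+K|x-y|$. The upper bound in (i) follows from \eqref{eq:barrier}. The lower bound follows by using the classical sub-solutions
$$
g(y)-\delta/2-K\sqrt{r^2+|x-y|^2}-(t-s)\big(h_+(K)+K\Lambda^2/r\big),\qquad r=\delta/(2K)\,.
$$
The upper semicontinuous envelope of $u$ is a sub-solution \cite[Lemma 4.2]{CIL}. By (i) it is admissible with datum $g$, so it equals $u$. In (ii), the function $\max\{u,w\}$, extended by $u$ outside $\O$, is admissible, hence not larger than $u$. The super-solution property follows from (ii) as in Perron's method \cite[Lemma 4.4]{CIL}.
\QED

\begin{Lemma}\label{le:convex}
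If every $H_\alpha$ is convex in $z$, then the sub-solutions of \eqref{HJ} in an open set form a convex set.
\end{Lemma}
\Proof We may take $\ep=1$. By \eqref{intro:growth}, the convex conjugate $L_\alpha(x,t,v)$ of $H_\alpha$ is finite and continuous. A function is a sub-solution if and only if, for all $\alpha$ and $v$, it satisfies the linear inequality
$$
{\cal L}w:=w_t-\Tr(a_\alpha D^2w)+v\cdot Dw\le L_\alpha(x,t,v)\,.
$$
Let $w_1,w_2$ be sub-solutions, and let $\theta w_1+(1-\theta)w_2-\varphi$ have a strict local maximum at $\xi$, with $\varphi$ smooth. Then
$$
\theta w_1(x,t)+(1-\theta)w_2(y,t)-\varphi(x,t)-n|x-y|^2
$$
has local maximum points with $(x_n,t_n)\to\xi$ and $n|x_n-y_n|^2\to0$. The theorem on sums \cite[Theorem 8.3]{CIL} and the local Lipschitz continuity of $\sigma_\alpha$ give
$$
{\cal L}\varphi(x_n,t_n)\le\theta L_\alpha(x_n,t_n,v)+(1-\theta)L_\alpha(y_n,t_n,v)+Cn|x_n-y_n|^2\,.
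$$
It remains to let $n\to\infty$.
\QED

\section{A Harnack type inequality}\label{se:harnack}
The results of this section are deterministic and do not use convexity. We shall assume one of the following two conditions:
\begin{equation}\label{hyp:a}
\|\sigma_\alpha(x,t)-\sigma_\alpha(y,t)\|^2\le\Lambda^2|x-y|\qquad\mbox{for all }\alpha,x,y,t,\omega\,,
\end{equation}
\begin{equation}\label{hyp:b}
h_-(r)\ge\frac{r^q}\Lambda-\Lambda\qquad\mbox{for some }q>2\mbox{ and all }r\ge0\,.
\end{equation}
After enlarging $\Lambda$, condition \eqref{hyp:a} holds whenever the $\sigma_\alpha$ are uniformly Lipschitz in $x$.

\begin{Lemma}\label{le:harnack}
Assume \eqref{hyp:a}. For every $A\ge1$ there is a constant $C$, depending only on $A$, $\Lambda$ and $h_\pm$, with the following property. Let $u$ be a maximal solution, and let the closed ball $\B$ of center $\xi_0=(x_0,t_0)$ and radius $r$ lie in the interior of its domain. If
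\begin{equation}\label{eq:cone}
-A|\xi-\xi_0|\le u(\xi)\le Ar\qquad\forall\xi\in\B\,,
\end{equation}
then
$$
u(x,t_0)\le C\,\big(u(x_0,t_0)+|x-x_0|+(A+1)\ep\big)\qquad\forall x\in B(x_0,r)\,.
$$
\end{Lemma}
\Proof By superlinearity we can choose $C\ge2A$ such that
\begin{equation}\label{eq:C}
\frac{h_-(C)}C\ge2\Lambda^2+(A+1)(1+\Lambda^2)+h_+(A+2)\,.
\end{equation}
Let $\rho(\xi)=\sqrt{\ep^2+|\xi-\xi_0|^2}$ and define, for $(y,t)\in\B$,
$$
w(y,t)=\max_{x\,:\,(x,t)\in\B}\Big\{\frac{u(x,t)}C-|x-y|\Big\}-(A+1)\rho(y,t)\,.
$$
This function is upper semicontinuous. The conclusion follows from the inequality $w(\xi_0)\le u(\xi_0)$, so it is enough to check the assumptions of Lemma~\ref{le:max}(ii).

Suppose $w(\hat y,\hat t)>u(\hat y,\hat t)$ and let $\hat x$ attain the maximum. By \eqref{eq:cone},
$$
\frac{u(\hat x,\hat t)}C-|\hat x-\hat y|>u(\hat y,\hat t)+(A+1)\rho(\hat y,\hat t)\ge\rho(\hat y,\hat t)>0\,.
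$$
Thus $|\hat x-\hat y|+\rho(\hat y,\hat t)<r/2$, and both $(\hat x,\hat t)$ and $(\hat y,\hat t)$ belong to $\B(\xi_0,r/2)$. Also $\hat x\ne\hat y$, since otherwise $u(\hat y,\hat t)$ would be positive and smaller than $u(\hat y,\hat t)/C$.

Let a smooth function $\varphi$ touch $w$ from above at $(\hat y,\hat t)$, and set $\psi=\varphi+(A+1)\rho$. Then $u(x,t)-C\psi(y,t)-C|x-y|$ has a local maximum at $(\hat x,\hat y,\hat t)$. In particular $|D\psi|=1$, all derivatives of $\psi$ being evaluated at $(\hat y,\hat t)$. By the theorem on sums there are matrices $X$ and $Y\le CD^2\psi$ such that $(C\psi_t,CD\psi,X)$ belongs to the closed parabolic superjet of $u$ at $(\hat x,\hat t)$ and
$$
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\frac{2C}{|\hat x-\hat y|}\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.
$$
Fix $\alpha$ and write $a'=a_\alpha(\hat x/\ep,\hat t/\ep)$, $a''=a_\alpha(\hat y/\ep,\hat t/\ep)$. The matrix inequality and \eqref{hyp:a} give $\ep\Tr(a'X)-\ep\Tr(a''Y)\le2C\Lambda^2$. Since $u$ is a sub-solution, $C\psi_t-\ep\Tr(a'X)+h_-(C)\le0$. Therefore
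$$
\psi_t-\ep\Tr(a''D^2\psi)\le2\Lambda^2-\frac{h_-(C)}C\,.
$$
Finally $|\rho_t|\le1$, $|D\rho|\le1$ and $0\le D^2\rho\le I/\ep$. Hence $|D\varphi|\le A+2$ and, by \eqref{eq:C},
$$
\varphi_t-\ep\Tr(a''D^2\varphi)+h_+(|D\varphi|)\le0\qquad\mbox{at }(\hat y,\hat t)\,.
$$
As $\alpha$ is arbitrary, this implies the sub-solution inequality.
\QED

In the super-quadratic case we use instead the one-sided bound of \cite[section 6]{CC}. Since we need it for unbounded semicontinuous functions, we include a proof, based on the barrier of \cite{CS}.

\begin{Lemma}\label{le:superq}
Assume \eqref{hyp:b} and let $p=q/(q-1)$. There is $C=C(q,\Lambda)$ such that every admissible $w$ satisfies
$$
w(x,t+\tau)\le w(y,t)+C\tau^{1-p}\big(|x-y|^2+\ep\tau\big)^{p/2}+\Lambda\tau\qquad\forall\tau>0\,.
$$
\end{Lemma}
\Proof Since $p<2$, we can define $\kappa>0$ by $(1-p/2)\kappa=2p\Lambda^2$. Let $S=|x|^2+\kappa\ep\tau$ and $U(x,\tau)=C\tau^{1-p}S^{p/2}$. Then
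$$
U_\tau-\ep\Tr(a_\alpha D^2U)\ge C\tau^{-p}S^{p/2-1}\big[p\Lambda^2\ep\tau-(p-1)|x|^2\big]\,.
$$
Where the bracket is negative, $|x|^2$ is comparable with $S$, so that $|DU|^q\ge cC^q\tau^{-p}S^{p/2}$ with $c=c(q,\Lambda)>0$. Thus $U+\Lambda\tau$ is a classical super-solution if $C$ is large. Now, for $\delta>0$ and bounded $\tau$, the function
$$
w(x,t+\tau)-w(y,t)-U(x-y,\tau)-(\Lambda+\delta)\tau
$$
tends to $-\infty$ as $|x|\to\infty$. Its upper limit as $\tau\to0$ is nonpositive, by upper semicontinuity. So it is nonpositive everywhere.
\QED

\begin{Corollary}\label{co:wells}
Assume \eqref{hyp:a} or \eqref{hyp:b}. Let $U$ be continuous in an open set $\O\subset\R^{N+1}$. Let $u^\ep$ be maximal solutions which, on each compact subset of $\O$, are defined and uniformly bounded for small $\ep$. Suppose that, whenever $(x,t)\in\O$, $\ep_k\to0$ and $t_k\to t$, there are points $x_k'\to x$ such that
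\begin{equation}\label{eq:peaks}
\liminf_{k\to\infty}u^{\ep_k}(x_k',t_k)\ge U(x,t)\,.
\end{equation}
Then $\underline u\ge U$ in $\O$.
\end{Corollary}
\Proof Let $\xi=(x,t)\in\O$, and choose $\ep_k\to0$ and $\xi_k=(x_k,t_k)\to\xi$ such that $u^{\ep_k}(\xi_k)\to\underline u(\xi)$. Under \eqref{hyp:b}, we apply \eqref{eq:peaks} at the times $t_k+\tau$. Lemma~\ref{le:superq} gives $U(x,t+\tau)\le\underline u(\xi)+\Lambda\tau$, and we let $\tau\to0$.

Assume now \eqref{hyp:a}, and suppose first that $\underline u\ge\underline u(\xi)-A|\cdot-\xi|$ in a ball $\B(\xi,2r)$ which is relatively compact in $\O$. We enlarge $A$ so that $u^\ep-\underline u(\xi)+1\le Ar$ there. For $\delta\in(0,1)$ and $k$ large, $u^{\ep_k}-\underline u(\xi)+\delta$ satisfies \eqref{eq:cone} in the ball of center $\xi_k$ and radius $r$. Lemma~\ref{le:harnack} and \eqref{eq:peaks} yield $U(\xi)-\underline u(\xi)\le C\delta$, with $C$ independent of $\delta$. So $U(\xi)\le\underline u(\xi)$.

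For a general $\xi$, let $\xi^n$ minimize $\underline u+n|\cdot-\xi|$ over a small closed ball around $\xi$. Then $\xi^n\to\xi$, and the previous case applies at $\xi^n$ for large $n$. Hence $U(\xi^n)\le\underline u(\xi^n)\le\underline u(\xi)$, and the continuity of $U$ completes the proof.
\QED

\section{Convex equations}\label{se:convex}
We can now state our main result.

\begin{Theorem}\label{th:main}
Let every $H_\alpha$ be convex in $z$, and assume \eqref{hyp:a} or \eqref{hyp:b}. Then there are a convex superlinear function $\bar H:\R^N\to\R$ and an event $\Omega_0$ of probability one with the following property. For every $\omega\in\Omega_0$ and every uniformly continuous $g$, the maximal solution $u^\ep$ of \eqref{HJ} with datum $g$ at time $0$ converges, locally uniformly in $\R^N\times[0,\infty)$, to the solution $\bar u$ of \eqref{intro:eff}.
\end{Theorem}

\subsection{Solutions with conical data}
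For an integer $K\ge1$, let $m_K^\ep(y,s;\cdot,\cdot)$ be the maximal solution with datum $K|\cdot-y|$ at time $s$. For $t>s$ we set
$$
M^\ep_K(y,s;x,t)=\sup_{x'\in\R^N}\big\{m_K^\ep(y,s;x',t)-K|x'-x|\big\}\,.
$$
The superscript is omitted when $\ep=1$. The function $M^\ep_K$ is $K$-Lipschitz in $x$. Using affine sub-solutions and Lemma~\ref{le:barrier} we find, for $|z|\le K$,
\begin{equation}\label{eq:Mbounds}
z\cdot(x-y)-(t-s)h_+(|z|)\le m^\ep_K\le M^\ep_K\le(t-s)L_+\Big(\frac{x-y}{t-s}\Big)+2K\Lambda\sqrt{\ep(t-s)}\,.
\end{equation}
By scaling and stationarity,
\begin{equation}\label{eq:scaling}
M_K^\ep(\xi;\xi',\omega)=\ep M_K\big(0;(\xi'-\xi)/\ep,\tau_{\xi/\ep}\,\omega\big)\,.
\end{equation}
If $\xi'=(x',t')$, then $m_K(\xi;\cdot)-M_K(\xi;\xi')$ is admissible from time $t'$ and lies below $K|\cdot-x'|$ at that time. So it lies below $m_K(\xi';\cdot)$ afterwards. For three points with increasing times, this gives
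\begin{equation}\label{eq:subadd}
M_K(\xi;\xi'')\le M_K(\xi;\xi')+M_K(\xi';\xi'')\,.
\end{equation}
Lastly, $M_K$ is measurable in $\omega$. Indeed, if the supremum defining it is restricted to a closed ball, the result depends upper semicontinuously on $F$, for locally uniform convergence. This follows from Lemma~\ref{le:max}(i) and the stability of sub-solutions under upper limits \cite[section 6]{CIL}.

\begin{Lemma}\label{le:shape}
There are convex functions $\bar L_K$, satisfying
\begin{equation}\label{eq:Lbounds}
\max_{0\le r\le K}\{r|v|-h_+(r)\}\le\bar L_K(v)\le L_+(v)\,,
\end{equation}
and an event $\Omega_0$ of probability one on which the following holds. For every $K$ and every $(y,s)$ there are points $(y_\ep,s_\ep)\to(y,s)$, with $s_\ep>s$, such that
\begin{equation}\label{eq:shape}
M_K^\ep(y_\ep,s_\ep;x,t)\to U(x,t):=(t-s)\bar L_K\Big(\frac{x-y}{t-s}\Big)
\end{equation}
locally uniformly in $\R^N\times(s,\infty)$.
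\end{Lemma}
\Proof Set $\ell_t(v,\omega)=M_K(0,0;tv,t,\omega)/t$. By \eqref{eq:Mbounds}--\eqref{eq:subadd} and Kingman's theorem \cite{Ki}, $\ell_n(v,\cdot)$ converges almost surely along the integers. The same inequalities give
\begin{equation}\label{eq:interp}
(n+2)\ell_{n+2}-C\le t\,\ell_t\le n\,\ell_n+C\qquad\mbox{for }n<t\le n+1\,,
\end{equation}
where $C$ is deterministic and locally bounded in $v$. So $\ell_t(v,\omega)$ has an almost sure limit $\ell(v,\omega)$ as $t\to\infty$.

For $s>0$ and $y\in\R^N$ we have
$$
M_K(0,0;y+tv,s+t,\omega)\le M_K(0,0;y,s,\omega)+t\,\ell_t(v,\tau_{(y,s)}\omega)\,.
$$
Since $M_K$ is Lipschitz in $x$, it follows that $\ell(v,\omega)\le\ell(v,\tau_{(y,s)}\omega)$. The two sides have the same law, so they agree almost surely. These translations generate $\R^{N+1}$, and therefore $\ell(v,\cdot)$ is a constant, which we call $\bar L_K(v)$. It satisfies \eqref{eq:Lbounds} by \eqref{eq:Mbounds}. Taking expectations in \eqref{eq:subadd} shows that it is convex.

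As $\ell_n$ is $K$-Lipschitz in $v$, the convergence is almost surely locally uniform in $v$. By Egorov's theorem and \eqref{eq:interp}, there is an event $E_K$ of positive probability such that $\ell_t\to\bar L_K$ locally uniformly in $v$ and uniformly in $\omega\in E_K$. Let $\Omega_0$ be the event on which \eqref{eq:ergodic} holds for all the $E_K$. If $\omega\in\Omega_0$, any given ball contains, for all small $\ep$, a point $\xi$ such that $\tau_{\xi/\ep}\omega\in E_K$. We can thus choose such points $\xi=(y_\ep,s_\ep)$ converging to $(y,s)$, with $s_\ep>s$. Then \eqref{eq:shape} follows from \eqref{eq:scaling}.
\QED

By convexity and \eqref{eq:Lbounds}, $\bar L_K$ is Lipschitz in $B(0,R)$ with a constant $C_R$ independent of $K$. From now on we fix $\omega\in\Omega_0$ and assume \eqref{hyp:a} or \eqref{hyp:b}.

\begin{Lemma}\label{le:m}
Let $K>C_R$. With the notation of Lemma~\ref{le:shape}, $m^\ep_K(y_\ep,s_\ep;\cdot,\cdot)\to U$ locally uniformly in the cone $\O=\{(x,t):|x-y|<R(t-s)\}$.
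\end{Lemma}
\Proof We write $m^\ep(x,t)$ and $M^\ep(x,t)$ for short. Since $m^\ep\le M^\ep\to U$, it suffices to verify assumption \eqref{eq:peaks} of Corollary~\ref{co:wells}. Let $(x,t)\in\O$, $\ep_k\to0$ and $t_k\to t$. Choose $x_k'$ such that
$$
m^{\ep_k}(x_k',t_k)\ge M^{\ep_k}(x,t_k)+K|x_k'-x|-1/k\,.
$$
We only have to show that $x_k'\to x$. Because $M^{\ep_k}\ge m^{\ep_k}$ is $K$-Lipschitz in space, every point $x''$ of the segment $[x,x_k']$ satisfies
$$
M^{\ep_k}(x'',t_k)\ge M^{\ep_k}(x,t_k)+K|x''-x|-1/k\,.
$$
If $x_k'$ did not converge to $x$, we would obtain in the limit points $x''\ne x$, arbitrarily close to $x$, with $U(x'',t)\ge U(x,t)+K|x''-x|$. This is impossible since $K>C_R$.
\QED

Convexity of the Hamiltonians has not been used so far. Let us fix a sequence $K_j\to\infty$ along which $\bar L_{K_j}$ converges locally uniformly to a function $\bar L$. By \eqref{eq:Lbounds}, $\bar L$ is finite, convex and superlinear. Hence so is
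$$
\bar H(z)=\max_{v\in\R^N}\{z\cdot v-\bar L(v)\}\,.
$$

\begin{Lemma}\label{le:corrector}
Let every $H_\alpha$ be convex in $z$. Given $z\in\R^N$, a ball $\B\subset\R^{N+1}$ and $\delta>0$, for all small $\ep$ there is a sub-solution $w^\ep$ of \eqref{HJ} in $\B$ such that $|w^\ep-z\cdot x+\bar H(z)t|\le\delta$ in $\B$.
\end{Lemma}
\Proof Let ${\cal G}$ be the set of pairs $(z,\lambda)$ for which the statement holds, for all $\B$ and $\delta$, with $\lambda$ in place of $\bar H(z)$. This set is closed, and it is convex by Lemma~\ref{le:convex}.

Let $v$ be a point at which $\bar L$ and all the $\bar L_K$ are differentiable. Take $R>|v|$, $K>C_R$ and $z=D\bar L_K(v)$. We apply Lemma~\ref{le:m} with $(y,s)=(-Tv,-T)$. As $T\to\infty$, the cone $\O$ eventually contains any given closed ball, on which
$$
U(x,t)-T\bar L_K(v)\to z\cdot(x-tv)+t\bar L_K(v)
$$
uniformly. So $(z,z\cdot v-\bar L_K(v))\in{\cal G}$. Letting $K=K_j\to\infty$, we obtain
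\begin{equation}\label{eq:inG}
\big(z,\,z\cdot v-\bar L(v)\big)\in{\cal G}
\end{equation}
for $z=D\bar L(v)$ and almost every $v$.

For an arbitrary $v$, the subdifferential $\partial\bar L(v)$ is the convex hull of the limits of $D\bar L(v_n)$, where $v_n\to v$ outside any prescribed null set \cite[Theorem 2.5.1]{Cl}. Hence \eqref{eq:inG} holds for all $v$ and all $z\in\partial\bar L(v)$. Since $\bar L$ is superlinear, every $z$ lies in some $\partial\bar L(v)$, and then $z\cdot v-\bar L(v)=\bar H(z)$.
\QED

\subsection{Proof of Theorem \ref{th:main}}
The solution of \eqref{intro:eff} is given by Hopf's formula
$$
\bar u(x,t)=\min_{y\in\R^N}\Big\{g(y)+t\bar L\Big(\frac{x-y}t\Big)\Big\}\,.
$$
In view of Lemma~\ref{le:max}(i), it is enough to identify the upper and lower limits of $u^\ep$ for $t>0$.

\medskip\noindent{\it Upper bound.} Fix $y$ and $\delta>0$. For large $K=K_j$ we have $g\le g(y)+\delta+K|\cdot-y|$. Let $(y_\ep,s_\ep)\to(y,0)$ be given by Lemma~\ref{le:shape}. By Lemma~\ref{le:barrier}, $u^\ep(\cdot,s_\ep)\le g(y)+2\delta+K|\cdot-y_\ep|$ for small $\ep$. Hence
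$$
u^\ep(x,t)\le g(y)+2\delta+M^\ep_K(y_\ep,s_\ep;x,t)\qquad\forall t>s_\ep\,.
$$
We let $\ep\to0$, then $j\to\infty$ and $\delta\to0$, and minimize over $y$. This shows that the upper limit of $u^\ep$ does not exceed $\bar u$.

\medskip\noindent{\it Lower bound.} We prove that $\underline u$ is a super-solution of \eqref{intro:eff}, by a variant of the perturbed test function method \cite{Ev}. Suppose that $\underline u-\varphi$ has a strict local minimum, equal to $0$, at a point $\xi_0$ where $\varphi_t+\bar H(D\varphi)=-\gamma<0$. Let $z=D\varphi(\xi_0)$ and, for $\theta\in(0,1)$, define $\psi$ by
$$
\varphi=(1-\theta)\big(z\cdot x-\bar H(z)t\big)+\theta\psi\,.
$$
Then $D\psi(\xi_0)=z$ and $\psi_t(\xi_0)=-\bar H(z)-\gamma/\theta$. If $\theta$ and then $r$ are small, $\psi_t+h_+(|D\psi|)\le-1$ in $\B=\B(\xi_0,r)$. So $\psi$ is a sub-solution of \eqref{HJ} in $\B$ for small $\ep$. We may also suppose that $\underline u\ge\varphi+4\delta$ for $r/2\le|\xi-\xi_0|\le r$, with some $\delta>0$.

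Let $w^\ep$ be given by Lemma~\ref{le:corrector}. By Lemma~\ref{le:convex}, $w=(1-\theta)w^\ep+\theta\psi+2\delta$ is a sub-solution in $\B$, and $\varphi+\delta\le w\le\varphi+3\delta$. For small $\ep$, the set $\{w>u^\ep\}$ is contained in $\B(\xi_0,r/2)$. Lemma~\ref{le:max}(ii) gives $u^\ep\ge\varphi+\delta$ in $\B$, which contradicts $\underline u(\xi_0)=\varphi(\xi_0)$.

Thus $\underline u$ is a super-solution, and it satisfies the bounds of Lemma~\ref{le:max}(i). By the comparison principle it lies above the Lipschitz solution of \eqref{intro:eff} issued from any Lipschitz datum $g'\le g$. Letting $g'\to g$ uniformly, we obtain $\underline u\ge\bar u$.
\QED

\section{Examples}\label{se:exa}
Two questions are suggested by Theorem~\ref{th:main}. Can convexity be replaced by a weaker condition? Can one dispense with both \eqref{hyp:a} and \eqref{hyp:b}? We show that the answer to each is negative when $N\ge2$. Both media are produced by the following version of the construction in \cite{Zi}.

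\begin{Lemma}\label{le:plant}
For every large $R$ let $P_R^+,P_R^-$ be smooth vector valued functions supported in a compact set $\Gamma_R\subset\B(0,2R)$. Suppose that, for each $r$, the volume of $\Gamma_R+\B(0,r)$ is $o(R^{N+1})$. Then there is a stationary ergodic field which, almost surely, is a locally finite sum of terms $P_R^\pm(\cdot-\xi)$ and has the following properties:
\begin{itemize}
\item[(i)] the corresponding sets $\xi+\Gamma_R$ are disjoint, and their union contains a given point with probability less than one;
\item[(ii)] for every ball $\B$ and either sign, the sum contains terms $P_R^\pm(\cdot-\xi)$ with $\xi\in R\,\B$ and $R$ arbitrarily large.
\end{itemize}
\end{Lemma}
\Proof Choose $R_0=1<R_1<R_2<\dots$, tending to infinity, such that $\Gamma_{R_j}+\B(0,jR_{j-1})$ has volume at most $4^{-j}R_j^{N+1}$. Let $\Xi_j$, $j\ge1$, be independent Poisson processes in $\R^{N+1}$ of intensity $R_j^{-N-1}$. This family is mixing under translations. We retain a point $\xi\in\Xi_j$ if $\xi+\Gamma_{R_j}$ meets no other set $\xi'+\Gamma_{R_i}$ with $\xi'\in\Xi_i$ and $i\ge j$. The field is the sum of the functions $P^\pm_{R_j}(\cdot-\xi)$ over the retained points, the sign being that of $(-1)^j$.

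The probability that $\Xi_j+\Gamma_{R_j}$ meets $\B(0,jR_{j-1})$ is at most $4^{-j}$. This gives (i), and shows that almost surely such an intersection occurs for finitely many $j$ only. In particular the sum is locally finite.

Let $\B\subset\B(0,k)$ be a ball with rational center and radius. Consider the event that $\Xi_j$ has exactly one point in $\B(0,(k+4)R_j)$ and that this point lies in $R_j\B$. These events are independent and have the same positive probability. So they occur for infinitely many $j$ of each parity. For large $j$ the point is retained, by the previous paragraph.
\QED

Below, $\chi:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

\subsection{Counterexample for every nonconvex Hamiltonian}
A nonconvex function is at a positive distance, in the uniform norm, from the set of convex functions. The next theorem therefore applies to it for all small $\eta$.

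\begin{Theorem}\label{th:nonconvex}
Let $N\ge2$ and $\eta>0$. Let $H:\R^N\to\R$ be continuous and superlinear, and suppose that there is no convex function $\Theta$ with $|H-\Theta|\le\eta$. Then there are a smooth stationary ergodic potential $V$, with $|V|\le\eta$ and bounded derivatives of all orders, a vector $z$, and numbers $\lambda_-<\lambda_+$ with the following property. Almost surely, for every diffusion matrix $a$ as in section~\ref{se:preli}, the maximal solution of
$$
u^\ep_t-\ep\Tr\Big(a\Big(\frac x\ep,\frac t\ep\Big)D^2u^\ep\Big)+H(Du^\ep)+V\Big(\frac x\ep,\frac t\ep\Big)=0\,,\qquad u^\ep(x,0)=z\cdot x\,,
$$
satisfies
$$
\liminf_{\ep\to0}u^\ep(0,1)\le-\lambda_+<-\lambda_-\le\limsup_{\ep\to0}u^\ep(0,1)\,.
$$
\end{Theorem}

Let $z\in\R^N$ and let $e$ be a unit vector. A {\em lower chord} of height $\lambda$ at $(z,e)$ is an affine function $\lambda+cs$ on an interval $[s_1,s_2]\ni0$, possibly reduced to a point, such that
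\begin{equation}\label{eq:chord}
\lambda+cs<H(z+se)+\eta\quad\forall s\in[s_1,s_2]\,,\qquad\lambda+cs_i<H(z+s_ie)-\eta\quad(i=1,2)\,.
\end{equation}
{\em Upper chords} are defined by reversing both inequalities and replacing $\eta$ with $-\eta$.

\begin{Lemma}\label{le:saddle}
Under the assumptions of Theorem~\ref{th:nonconvex}, there are a point $z$, a lower chord of height $\lambda_+$ at some $(z,e_+)$, and an upper chord of height $\lambda_-$ at some $(z,e_-)$, such that $\lambda_-<\lambda_+$.
\end{Lemma}
\Proof Let $T^+(z,e)$ be the supremum of the heights of lower chords, and $T^-(z,e)$ the infimum of the heights of upper chords. Both belong to $[H(z)-\eta,H(z)+\eta]$. As functions of $z$, $T^+$ is lower semicontinuous and $T^-$ is upper semicontinuous.

\medskip\noindent{\sc Step 1:} We claim that $T^-(z,e)\le T^+(z,e)$.

Otherwise, choose $\lambda$ strictly between these numbers and set $\phi_c(s)=H(z+se)-\lambda-cs$, so that $|\phi_c(0)|<\eta$. Let $R_\pm$ be the set of $c$ for which there is $s_2>0$ with $|\phi_c|\le\eta$ on $[0,s_2]$ and $\phi_c(s_2)=\pm\eta$. Define $L_\pm$ likewise on the negative half-line. By superlinearity these four sets are closed, and $R_+\cup R_-=L_+\cup L_-=\R$.

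If $c\in R_+\cap L_+$, there are lower chords of every height smaller than $\lambda$, which is impossible. Similarly $R_-\cap L_-=\emptyset$. So $\R$ is the disjoint union of the closed sets $R_+\cap L_-$ and $R_-\cap L_+$. The first contains all large negative $c$, and the second all large positive $c$. This contradicts the connectedness of $\R$.

\medskip
Assume from now on that the lemma is false, that is, $T^+(z,e)\le T^-(z,e')$ for all $z,e,e'$. By Step 1 all these numbers equal a function $\Theta(z)$, which is continuous and satisfies $|\Theta-H|\le\eta$. We shall reach a contradiction by proving that $\Theta$ is convex.

\medskip\noindent{\sc Step 2:} $\Theta$ is locally concave in $\{\Theta<H+\eta\}$ and locally convex in $\{\Theta>H-\eta\}$.

Let $\Theta(z)<H(z)+\eta$ and take upper chords $\lambda_n+c_ns$ at $(z,e)$, defined on $[s_1^n,s_2^n]$, with $\lambda_n\to\Theta(z)$. Passing to a subsequence and changing $e$ into $-e$ if necessary, we may assume $c_n\ge0$. Then $H(z+s^n_1e)+\eta<\lambda_n$, so $s_1^n\le-d$ for some $d>0$ and all large $n$. The inequality $\lambda_n-c_nd>H(z-de)-\eta$ shows that $c_n$ is bounded. Therefore $s_2^n$ is also bounded away from $0$.

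An upper chord is an upper chord at each of its points, so $\Theta(z+se)\le\lambda_n+c_ns$ on $[s_1^n,s_2^n]$. In the limit we find $c$ such that $\Theta(z+se)\le\Theta(z)+cs$ for small $|s|$. A continuous function on an interval which is locally supported from above by a line at every point is concave. This proves the first assertion, and the second is symmetric.

\medskip\noindent{\sc Step 3:} Let $Z$ be the closed set of points having no neighborhood in which $\Theta$ is convex. We show that $Z$ is empty.

If not, by superlinearity $\Theta(z)-\sqrt{1+|z|^2}$ attains its minimum over $Z$ at some $z_0$. By Step 2, $\Theta$ is concave in a ball $B$ centered at $z_0$, and so the function we minimized is strictly concave in $B$. Using one of its supergradients at $z_0$, we find a unit vector $n$ such that $n\cdot(z-z_0)>0$ for all $z\in Z\cap B$ other than $z_0$. The connected set
$$
B^-=\{z\in B:\ n\cdot(z-z_0)\le0,\ z\ne z_0\}
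$$
is thus contained in a component $O$ of $B\setminus Z$.

In $O$ the function $\Theta$ is both locally convex and concave, so it coincides with an affine function $l$. By concavity, $\Theta\le l$ in $B$ and $\Theta\ge l$ in the convex hull of $O$. This hull is open. Since $N\ge2$, it contains $z_0$, which is the midpoint of two points of $B^-$. So $\Theta$ is affine near $z_0$, a contradiction.
\QED

\begin{Remark}\rm
Step 3 is a nonsmooth analogue, for graphs, of the theorem of Chern and Lashof \cite{CL} that a closed surface in $\R^3$ with nonnegative Gauss curvature is convex.
\end{Remark}

\noindent{\it Proof of Theorem \ref{th:nonconvex}: }
Let $c_\pm$ be the slopes of the chords of Lemma~\ref{le:saddle}. We let $V$ be the field of Lemma~\ref{le:plant} associated with
$$
P_R^\pm(x,t)=\pm\eta\,\chi\Big(\frac{x\cdot e_\pm-c_\pm t}{\sqrt R}\Big)\,\chi\Big(\frac{|(x,t)|}R\Big)\,,
$$
$\Gamma_R$ being the union of the two supports. Let $u$ be the maximal solution for $\ep=1$, so that $u^\ep(0,1)=\ep u(0,1/\ep)$. Comparison with affine functions, as in Lemma~\ref{le:barrier}, gives $|u-z\cdot x|\le C_0t$ for a constant $C_0$.

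Let $[s_1,s_2]$ be the interval of the lower chord. Take a smooth convex function $\psi\ge0$ with $\psi'=s_1$ on $(-\infty,-1]$ and $\psi'=s_2$ on $[1,\infty)$. Choose $\kappa>0$ so small that \eqref{eq:chord} remains true, with a positive margin, when the argument of $H$ is moved by at most $\kappa$. Fix $\theta\in(0,1/4)$ with $(C_0+|\lambda_+|)\theta\le\kappa/2$, and let $\delta\in(0,\theta)$.

For arbitrarily large $R$, the potential contains a term $P_R^+(\cdot-\xi_*)$ with $\xi_*=(x_*,t_*)\in\B((0,\theta R),\delta R)$. In the cylinder $Q=B(0,R/2)\times(0,\theta R]$ consider
$$
W=z\cdot x-\lambda_+t+\sqrt R\,\psi\Big(\frac{(x-x_*)\cdot e_+-c_+(t-t_*)}{\sqrt R}\Big)+\kappa\sqrt{R+|x|^2}\,.
$$
Where the argument of $\psi$ lies in $[-1,1]$, we have $V=\eta$. Elsewhere $\psi'\in\{s_1,s_2\}$ and $V\ge-\eta$. Since $D^2W=O(R^{-1/2})$, it follows from \eqref{eq:chord} that $W$ is a strict classical super-solution in $Q$ for large $R$. By the choice of $\theta$, $u\le W$ on the parabolic boundary of $Q$. Hence
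$$
u(0,\theta R)\le-\lambda_+\theta R+C\delta R+C\sqrt R\,,
$$
with $C$ independent of $\delta$ and $R$. Letting $R\to\infty$ and then $\delta\to0$, we obtain the first inequality. The other one is proved in the same way from the upper chord and the terms $P_R^-$, by comparing the lower semicontinuous envelope of $u$ with a strict classical sub-solution.
\QED

\subsection{Counterexample for rough diffusions}
The next result shows that the exponent $2$ in \eqref{hyp:b} cannot be lowered or attained.

\begin{Theorem}\label{th:rough}
Let $N\ge2$ and $1<q\le2$. There are bounded, smooth, jointly stationary and ergodic fields $\sigma$ and $V$ for which equation \eqref{intro:HJ}, with $H=|z|^q+V$, does not homogenize. If $q<2$ then, almost surely, there is no continuous $\bar H$ such that $u^\ep$ converges in $L^1_{\rm loc}$ to the solution of \eqref{intro:eff} for every Lipschitz datum.
\end{Theorem}
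\Proof It is convenient to reverse time and to put $f=-V$. We study
\begin{equation}\label{eq:back}
{\cal N}[u]:=-u_t-\Tr(\sigma\sigma^*D^2u)+|Du|^q=f\qquad{\rm in}\quad\R^N\times(-\infty,0)\,,
\end{equation}
with a terminal datum at $t=0$. Let $p=q/(q-1)$ and write $|z|^q=\max_v\{-z\cdot v-c_q|v|^p\}$. By the comparison principle for linear equations, admissible sub-solutions satisfy, for every $v\in\R^N$ and $t<t'$,
\begin{equation}\label{eq:subopt}
u(x,t)\le\E\Big[u(X_{t'},t')+\int_t^{t'}\big(c_q|v|^p+f(X_s,s)\big)ds\Big],
\end{equation}
where $dX_s=v\,ds+\sqrt2\,\sigma(X_s,s)\,dW_s$ and $X_t=x$. Here the expectation refers to the Brownian motion $W$ only.

Fix $\nu\in(0,1/4]$ with $c_q\nu^p\le\nu/2$, and set $\lambda=\nu/10$. Let $e$ be the first basis vector and $\Pi(y)=I-y\otimes y/|y|^2$. For $|z|\le1$ we put $\ell(x,t)=z\cdot x+\lambda t$; if $q=2$ we only consider $z=0$. Below $R$ is large, and $C$ denotes constants depending on $N$ and $q$ only.

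\medskip\noindent{\sc Step 1:} {\it Tubes.}
If $\rho=\rho(R)\in(0,1/10)$ is small enough, there is a smooth nonincreasing function $\beta$ such that
$$
\beta=1\ \mbox{ on }[0,4\rho]\,,\qquad\beta=0\ \mbox{ on }[1/2,\infty)\,,\qquad s\,|\beta'(s)|\le\frac1{8R}\,.
$$
Let $\varsigma$ be a smooth function with values in $[0,1]$, supported in $(2\rho,1)$ and equal to $1$ on $[3\rho,2/3]$. Let $\gamma(t)$ be an affine path with $|\dot\gamma|\le1$, and write $y=x-\gamma(t)$. The {\em tube} of radius $r\le1$ around $\gamma$ is the diffusion
$$
\sigma=\varsigma(|y|/r)\,\Pi(y)\,,
$$
and its {\em core} is the set $\{|y|\le\rho r\}$. Given a function $\mu(t)\in[0,4R]$ with $\dot\mu\le2$, we define
\begin{equation}\label{eq:well}
w=\ell-\mu(t)\,\beta(|y|/r)+\theta(y)\,,\qquad\theta(y)=\chi\Big(\frac{|y|}{\rho r}\Big)(2\rho r-z\cdot y)\,.
\end{equation}
Note that $0\le\theta\le1$, that $|D\theta|\le C$, and that $\beta(|y|/r)=1$ on the support of $\theta$. We claim that, for a constant $G\ge1$ independent of $R$ and $r$,
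\begin{equation}\label{eq:tube}
{\cal N}[w]=\dot\mu-\lambda-z\cdot\dot\gamma\quad\mbox{in the core}\,,\qquad{\cal N}[w]\le G\quad\mbox{elsewhere}\,.
\end{equation}
Indeed, in the core $w$ depends on $t$ only. For $|y|\le4\rho r$ the second order term vanishes, while $|Dw|\le C$ and $-w_t\le C$. For $|y|>4\rho r$ we have $Dw=z+ky/|y|$, where $0\le k\le1/(2|y|)$, and $\sigma=\Pi(y)$ if $k\ne0$. Therefore $\Tr(\sigma\sigma^*D^2w)=(N-1)k/|y|\ge2k^2$, and
$$
{\cal N}[w]\le2+k-2k^2+(1+k)^2\le6\,.
$$

\medskip\noindent{\sc Step 2:} {\it A fork.}
The {\em stem} is the tube of radius $1$ around $\gamma=0$, for $-R\le t\le0$. The two {\em branches} are the tubes of radius $\lambda d$ around
$$
\gamma_\pm(t)=\pm(d+\nu t)e\,,\qquad0\le t\le R\,.
$$
The number $d\le\rho\lambda/4$ will be chosen last. Smooth factors depending on $t$ switch the stem on during $(-R-1,-R)$ and off during $(0,\rho)$. They switch the branches on during $(-d^2,0)$ and off during $(R,R+1)$. These three diffusions have disjoint supports.

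Inside the core of the stem we add two more diffusions. We describe them in the variables $\zeta=x/d$ and $s=t/d^2$, by means of parameters $\kappa\in(0,1)$ and $M>7$. All cut-off functions are smooth, with values in $[0,1]$.
\begin{itemize}
\item The first is $\vartheta_0(s)\varsigma_0(|\zeta|)\Pi(\zeta)$. Here $\varsigma_0$ is supported in $(0,4)$ and equals $1$ on $[\kappa,3]$, while $\vartheta_0$ is supported in $(-M,-M+6)$ and $\int\vartheta_0^2\ge4$.
\item The second is $\vartheta_1(s)\varsigma_1(\zeta)\,e\otimes e$. Here $\varsigma_1$ is positive exactly in $B(0,1)$, and $\vartheta_1$ is supported in $(-M+6,-1)$.
\end{itemize}
Under the second diffusion, the process $\zeta$ started at the origin is a martingale on the segment $[-e,e]$. It tends to one of the endpoints as $\int\vartheta_1^2\to\infty$. We fix $M$ and $\vartheta_1$, depending on $R$ but not on $d$, so that at $s=-1$ it is within distance $\rho\lambda/4$ of $\pm e$ with probability at least $1-1/R$.

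Finally, we choose a smooth function $f$ with values in $[-1,G]$ such that:
\begin{itemize}
\item $f=G$ outside the cores of the stem and of the branches, and $f\ge1$ for $t\le0$;
\item $f(0,t)=1$ for $-R+1\le t\le-1$;
\item $f=-1$ for $|x-\gamma_\pm(t)|\le\rho\lambda d/2$ and $1\le t\le R-1$.
\end{itemize}

\medskip\noindent{\sc Step 3:} {\it For the coefficients of Step 2 there is a sub-solution $w\le\ell+1$ of \eqref{eq:back} in $\R^{N+1}$ which equals $\ell$ outside the three tubes.}

We take $w=\ell$ for $t<-R$ and for $t\ge R$. For $0\le t<R$ we use \eqref{eq:well} in each branch, with
$$
\mu_\pm(t)=1+(R-t)(1-\lambda\mp\nu z_1)\,,
$$
and $w=\ell$ elsewhere. By \eqref{eq:tube}, ${\cal N}[w]=-1$ in the cores, and so ${\cal N}[w]\le f$.

For $-R\le t<0$ we use \eqref{eq:well} in the stem, with
$$
\mu_0(t)=(1+\lambda)(t+R)-\int_{-R}^tS(t')\,dt'\,.
$$
The function $S\ge0$, to be chosen, vanishes for $t<-Md^2$. For $-Md^2\le t<0$ we also add to $w$ the term $\nu Rz_1\Phi(x/d,t/d^2)$, where
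$$
\Phi(\zeta,s)=\zeta_1\,\chi\Big(\frac{|\zeta|^2+b(s)}4\Big),\qquad b(s)=2(N-1)\int_s^0\vartheta_0^2\,.
$$
The function $\Phi$ vanishes for $s\le-M$ and for $|\zeta|\ge3$. It satisfies $|\Phi|\le3$ and $|D\Phi|\le C$. For $s\ge-M+6$ it does not depend on $s$, and equals $\zeta_1$ in $B(0,2)$. Thus neither the second diffusion nor the switching on of the branches acts on $\Phi$. A direct computation gives $\Phi_s+\vartheta_0^2\,\Tr(\Pi(\zeta)D^2\Phi)=0$, so that
$$
\big|\Phi_s+\vartheta_0^2\varsigma_0^2\,\Tr(\Pi(\zeta)D^2\Phi)\big|\le C\kappa\,\vartheta_0^2\,.
$$
It follows that ${\cal N}[w]\le1$ in the core of the stem if we take, on $[-Md^2,0]$,
$$
S=C|z_1|\Big(\frac{R\kappa\,\vartheta_0^2}{d^2}+\Big(\frac Rd\Big)^q\Big)\,.
$$
Outside the core, ${\cal N}[w]\le G$ by \eqref{eq:tube}. We have $\int S\le C|z_1|(R\kappa+MR^qd^{2-q})$. Since $q<2$ or $z=0$, we can fix $\kappa$ and then $d$ so that $\int S\le\lambda R$ and $Md^2\le1$. In particular $\mu_0(0)\ge R$, and $w\le\ell+1$ for large $R$.

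A piecewise classical sub-solution of \eqref{eq:back} is a viscosity sub-solution if it only jumps upwards as $t$ increases. This is clearly the case at $t=\pm R$. Just before $t=0$ we have $w\le\ell$ for $|x|\ge3d$, and
$$
w\le\ell+1-R+\nu Rz_1\Phi\le\ell\qquad\mbox{for }|x|\le3d\,.
$$
At $t=0$, $w$ differs from $\ell$ only in the balls $B(\pm de,\lambda d)$, where $w\ge\ell-1-R+\lambda R\pm\nu Rz_1$. In these balls $|\Phi\mp1|\le\lambda$. So the jump is at least $(1-\nu)\lambda R-2$, which is positive for large $R$.

\medskip\noindent{\sc Step 4:} {\it The medium, and a lower bound.}
Let $\Gamma_R$ be the set of points within distance $3R^{2/3}$ of the axes of the three tubes. We apply Lemma~\ref{le:plant} to $P_R^\pm=(\sigma,f-G)$ and obtain random fields, again denoted by $\sigma$ and $f$.

The forks are disjoint, so the sub-solutions of Step 3 can be glued together. Hence the maximal solution with terminal datum $z\cdot x$ satisfies $u\ge\ell-1$ outside the forks. By Lemma~\ref{le:plant}(i) and \eqref{eq:ergodic}, any $L^1_{\rm loc}$ limit of $u^\ep=\ep u(\cdot/\ep)$ as $\ep\to0$ is at least $\ell$.

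Suppose that $q<2$ and that an effective Hamiltonian exists in the $L^1_{\rm loc}$ sense. Then $\bar H(z)\le\lambda$ for $|z|\le1$. By comparison, the effective solution with terminal datum $-|x_1|$ satisfies
\begin{equation}\label{eq:lower}
\bar u(x,t)\ge-|x_1|-\lambda|t|\,.
\end{equation}

\medskip\noindent{\sc Step 5:} {\it An upper bound, and the conclusion.}
Let $u$ be the maximal solution with terminal datum $g$, where $g=-|x_1|$ if $q<2$ and $g=0$ if $q=2$. Lemma~\ref{le:barrier} gives
\begin{equation}\label{eq:rough}
u(x,t)\le g(x)+C(1+|t|)\,.
\end{equation}
Fix a small $\delta>0$. For arbitrarily large $R$ there is a fork of size $R$ centered at a point $(x_*,t_*)$ within distance $\delta R$ of $(0,-(1+2\delta)R)$.

Consider a point at time $t_*-d^2$ which lies within distance $\rho\lambda d/4$ of $x_*\pm de$. Moving from it with velocity $\pm\nu e$ until time $t_*+R$, one meets no diffusion, and $f=-1$ along the way except for a time at most $3$. By \eqref{eq:subopt} and \eqref{eq:rough}, the value of $u$ at this point is at most
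\begin{equation}\label{eq:branch}
(c_q\nu^p-1)R+g(\nu Re)+C\delta R\,.
\end{equation}
If $q=2$, this is less than $-R/2$, whereas Step 4 forces any limit of $u^\ep$ to be at least $-\lambda|t|$. So $u^\ep$ does not converge locally uniformly to a continuous function.

Let now $q<2$. Then \eqref{eq:branch} is at most $-R-\nu R/2+C\delta R$. We apply \eqref{eq:subopt} with $v=0$ from $(x_*,t_*-R-1)$ up to time $t_*-d^2$. The process stays at $x_*$, at a cost at most $R+C$, until the second diffusion of Step 2 acts. With probability at least $1-1/R$ it then reaches a point where the bound \eqref{eq:branch} holds. Using \eqref{eq:rough} on the complementary event, we get
$$
u(x_*,t_*-R-1)\le-\nu R/2+C\delta R\,.
$$
Let $t_1=t_*-R-1-R^{2/3}$. Because the sets $\xi+\Gamma_R$ are disjoint, $\sigma=0$ in the cylinder $B(x_*,R^{2/3})\times[t_1,t_*-R-1]$. Moving along straight lines, we obtain the same bound, with a larger $C$, at time $t_1$ in $B(x_*,R^{2/3})$. Together with \eqref{eq:rough} this yields
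$$
u(x,t_1)\le-\nu R/2+C\delta R+CR^{1/3}|x-x_*|\qquad\forall x\in\R^N\,.
$$
We now use Lemma~\ref{le:barrier} with $K=CR^{1/3}$ and $|v|\le2$. The last term of \eqref{eq:barrier} is $O(R^{5/6})$. So, for $\ep=1/R$ and $R$ large,
$$
u^\ep(x,t)\le-\frac\nu2+C\delta\qquad\mbox{for }|x|\le\delta\,,\quad-2-6\delta\le t\le-2-5\delta\,.
$$
On this set \eqref{eq:lower} gives $\bar u\ge-\nu/5-C\delta$. For small $\delta$, this is incompatible with the convergence of $u^\ep$ to $\bar u$ in $L^1_{\rm loc}$.
\QED

\begin{Remark}\rm
For $q=2$ we have only disproved locally uniform convergence. We do not know whether convergence in $L^1_{\rm loc}$ always holds for convex Hamiltonians of quadratic growth when \eqref{hyp:a} is dropped.
\end{Remark}

\begin{thebibliography}{99}\small
\bibitem{AS} S.N. Armstrong, P.E. Souganidis, Stochastic homogenization of Hamilton-Jacobi and degenerate Bellman equations in unbounded environments, J. Math. Pures Appl. 97 (2012).
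\bibitem{AT} S.N. Armstrong, H.V. Tran, Stochastic homogenization of viscous Hamilton-Jacobi equations and applications, Anal. PDE 7 (2014).
\bibitem{ATY} S.N. Armstrong, H.V. Tran, Y. Yu, Stochastic homogenization of a nonconvex Hamilton-Jacobi equation, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{BL} Y. Bakhtin, L. Li, Weakly mixing smooth planar vector field without asymptotic directions, Proc. Amer. Math. Soc. 148 (2020).
\bibitem{CC} P. Cannarsa, P. Cardaliaguet, H\"older estimates in space-time for viscosity solutions of Hamilton-Jacobi equations, Comm. Pure Appl. Math. 63 (2010); arXiv:0903.5197.
\bibitem{CS} P. Cardaliaguet, L. Silvestre, H\"older continuity to Hamilton-Jacobi equations with superquadratic growth in the gradient and unbounded right-hand side, Comm. Partial Differential Equations 37 (2012).
\bibitem{CL} S.-S. Chern, R.K. Lashof, On the total curvature of immersed manifolds II, Michigan Math. J. 5 (1958).
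\bibitem{Cl} F.H. Clarke, Optimization and Nonsmooth Analysis, Wiley, 1983.
\bibitem{CIL} M.G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{Ev} L.C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).
\bibitem{FFZ} W.M. Feldman, J.-B. Fermanian, B. Ziliotto, An example of failure of stochastic homogenization for viscous Hamilton-Jacobi equations without convexity, J. Differential Equations 280 (2021).
\bibitem{FS} W.M. Feldman, P.E. Souganidis, Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations, J. Math. Pures Appl. 108 (2017).
\bibitem{JKO} V.V. Jikov, S.M. Kozlov, O.A. Oleinik, Homogenization of Differential Operators and Integral Functionals, Springer, 1994.
\bibitem{Jin} G. Jin, Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations, arXiv:2612.01450.
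\bibitem{JST} W. Jing, P.E. Souganidis, H.V. Tran, Stochastic homogenization of viscous superquadratic Hamilton-Jacobi equations in dynamic random environment, Res. Math. Sci. 4 (2017).
\bibitem{Ki} J.F.C. Kingman, The ergodic theory of subadditive stochastic processes, J. Roy. Statist. Soc. Ser. B 30 (1968).
\bibitem{KRV} E. Kosygina, F. Rezakhanlou, S.R.S. Varadhan, Stochastic homogenization of Hamilton-Jacobi-Bellman equations, Comm. Pure Appl. Math. 59 (2006).
\bibitem{KV} E. Kosygina, S.R.S. Varadhan, Homogenization of Hamilton-Jacobi-Bellman equations with respect to time-space shifts in a stationary ergodic medium, Comm. Pure Appl. Math. 61 (2008).
\bibitem{LS} P.-L. Lions, P.E. Souganidis, Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media, Comm. Partial Differential Equations 30 (2005).
\bibitem{RT} F. Rezakhanlou, J.E. Tarver, Homogenization for stochastic Hamilton-Jacobi equations, Arch. Ration. Mech. Anal. 151 (2000).
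\bibitem{Sc} R.W. Schwab, Stochastic homogenization of Hamilton-Jacobi equations in stationary ergodic spatio-temporal media, Indiana Univ. Math. J. 58 (2009).
\bibitem{So} P.E. Souganidis, Stochastic homogenization of Hamilton-Jacobi equations and some applications, Asymptot. Anal. 20 (1999).
\bibitem{Zi} B. Ziliotto, Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample, Comm. Pure Appl. Math. 70 (2017).
\end{thebibliography}

\end{document}
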